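\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmInt}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
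\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Potential density of lines and twisted cubics on every cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rational points are potentially dense on the Fano variety of lines of every smooth cubic fourfold defined over a number field. This was known for sufficiently general cubics by work of Amerik and Voisin.

The same holds for the Lehn--Lehn--Sorger--van Straten eightfold of every such cubic not containing a plane. Thus Campana's conjecture on potential density is true for all members, defined over number fields, of two locally complete families of irreducible holomorphic symplectic varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Rational curves of small degree on a smooth cubic fourfold $Y\subset\PP^5$ produce irreducible holomorphic symplectic (IHS) varieties. The lines form a fourfold $F(Y)$, by Beauville and Donagi \cite{BD}. If $Y$ contains no plane, the space $M_3(Y)$ of generalized twisted cubics is a $\PP^2$-fibration over a blow-up of an IHS eightfold $Z(Y)$, by Lehn, Lehn, Sorger, and van Straten \cite{LLSvS}. Lahoz, Lehn, Macr\`i, and Stellari \cite{LLMS} described $Z(Y)$, for $Y$ very general, as a moduli space of stable objects in the Kuznetsov component of $Y$. Both families are locally complete. They are therefore natural test cases for conjectures on IHS varieties which cannot be reduced to statements about K3 surfaces.

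This paper is about one such conjecture. Rational points on a variety defined over a number field are \emph{potentially dense} if they become Zariski dense after a finite extension of the field. Campana's conjectures \cite{Ca} predict this property for all smooth projective varieties with trivial canonical class. For simply connected ones, most of the evidence relies on a fibration in abelian varieties or on an infinite automorphism group \cite{BT,HT}. An IHS variety of Picard number one has neither.

Amerik and Voisin \cite{AV} overcame this difficulty by using the rational self-map $\varphi$ of $F(Y)$ found by Voisin \cite{V1}. They proved potential density on $F(Y)$ for sufficiently general cubic fourfolds over number fields, including examples of Picard number one. Their argument was later simplified by Amerik, Bogomolov, and Rovinsky \cite{ABR}, again for general cubics. Our goal is to remove all assumptions on $Y$.

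\begin{thmInt}
Let $Y$ be any smooth cubic fourfold defined over a number field. Then rational points are potentially dense on the following varieties:
\begin{enumerate}[{\rm(1)}]
\item\label{m1} the Fano variety of lines $F(Y)$;
\item\label{m2} the eightfold $Z(Y)$ and the space $M_3(Y)$, if $Y_{\Qb}$ contains no plane;
\item\label{m3} the intermediate Jacobian fibration $J(Y)$ of the smooth hyperplane sections of $Y$.
\end{enumerate}
\end{thmInt}

The variety $J(Y)$ is birational to an IHS tenfold of O'Grady type \cite{LSV,Sa}. The substance of the theorem is Part~\eqref{m1}, from which the other two parts follow quickly. We also obtain potential density on the Hilbert square of every K3 surface of geometric Picard number one and degree $2(n^2+n+1)$, $n\geq2$ (see Corollary~\ref{cor:K3}).

The overall plan is that of \cite{AV}. One starts with a Lagrangian surface $\Lambda\subset F(Y)$ dominated by an abelian surface, and tries to show that the surfaces $\varphi^n(\Lambda)$ are Zariski dense. We also take from \cite{AV} the use of hyperplane sections with three nodes to find $\Lambda$, and of an $\ell$-adic Abel--Jacobi invariant, specialized by the method of Serre and Terasoma \cite{Se,Te}.

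Since we cannot move $Y$, we have no information on the monodromy of the family of abelian surfaces. As far as we know, it could be isotrivial or split. What replaces the generality of $Y$ is a computation of degrees. The non-degeneracy of the symplectic form allows us to choose $\Lambda$ so that its invariant is non-zero on every non-zero abelian subvariety (see Proposition~\ref{prop:choice}). The map $\varphi$ multiplies the invariant by $-2$. Suppose that the orbit of $\Lambda$ is not dense and that $F(Y)$ has Picard number at most $14$. We show that $\varphi$ must then have degree exactly $16$ on a periodic surface or divisor in the closure of the orbit. This is the degree of $\varphi$ itself, so the surface or divisor is totally invariant, and two elementary facts rule this out (see Corollary~\ref{cor:divisor} and Lemma~\ref{lem:nine}). When the Picard number is at least $15$, the variety $F(Y)$ is birational to the Hilbert square of an elliptic K3 surface, and \cite{BT} applies.

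We do not prove that a single algebraic point has a dense orbit under $\varphi$, and we do not treat the other moduli spaces of stable objects in the Kuznetsov component.

\subsection*{Plan of the paper}
Section~\ref{sec:setting} contains the properties of $\varphi$ that we need and the construction of a covering family of abelian surfaces for an arbitrary $Y$. In Section~\ref{sec:ext} we define the invariant and choose the surface $\Lambda$. We prove that its orbit is infinite in Section~\ref{sec:infinite}, and we study the case where the orbit lies in a divisor in Section~\ref{sec:divisor}. The proof of the Main Theorem is completed in Section~\ref{sec:proof}.

\subsection*{Notation}
We fix an embedding $\Qb\subset\CC$ and a prime $\ell$. Varieties are defined over $\Qb$ unless otherwise stated. Rational cohomology is that of the complex points, and we identify $H^i(-,\QQ)\otimes\QQ_\ell$ with \'etale cohomology. The letter $K$ denotes a number field over which the data under consideration are defined, and $G_K$ is its absolute Galois group.

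We call a form on a smooth complex variety $W$ \emph{extendable} if it is holomorphic on a smooth compactification of $W$. Pull-backs of extendable forms are extendable. An extendable form with zero class in $H^*(W,\CC)$ is zero \cite[Section~3.2]{De}.

\section{The geometric setting}\label{sec:setting}

From now on $Y$ is a smooth cubic fourfold over $\Qb$. We write $F:=F(Y)$, and we denote by $\sigma$ a symplectic form and by $g$ the Pl\"ucker class. In this section we check that the geometric input of the proof is available without any assumption on $Y$.

\subsection{The Voisin map}

Let $\cS$ and $\cQ$ be the tautological subbundle and quotient bundle on $F$. The equation of $Y$ induces a map $\Sym^2\cS\to\cQ^\vee$. A line $L$ is \emph{of the first type} if this map is injective at $L$. In that case there is a unique plane $P_L$ tangent to $Y$ along $L$.

Let $U\subset F$ be the open set of lines of the first type which lie on no plane contained in $Y$. The lines not of the first type form a surface, and $Y$ contains finitely many planes (see \cite[Section~7]{CG} and \cite[Chapters~2 and~6]{Hu}). Hence $\dim(F\setminus U)\leq2$ and $H^2(U,\QQ)=H^2(F,\QQ)$. The \emph{Voisin map} $\varphi\colon U\to F$ is defined by
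\[
P_L\cap Y=2L+\varphi(L).
\]
The next lemma is due to Voisin \cite{V1} and Amerik \cite{Am}. We include a proof which covers all $Y$.

\begin{lem}\label{lem:voisin}
The endomorphism $\varphi^*$ of $H^2(F,\QQ)$ is multiplication by $7$ on $g$ and by $-2$ on the primitive cohomology. Moreover, $\varphi^*\sigma=-2\sigma$, and $\varphi$ is \'etale of generic degree $16$. In particular, every fiber of $\varphi$ has at most $16$ points.
\end{lem}

\begin{proof}
The universal line induces an isomorphism $\alpha\colon H^4(Y,\QQ)\to H^2(F,\QQ)$. It preserves the primitive parts and sends $h^2$ to $g$, where $h$ is the hyperplane class \cite{BD}. Let $\cP$ be the rank three bundle on $U$ formed by the planes $P_L$. The line bundle $(\cP/\cS)^\vee$ is the cokernel of $\Sym^2\cS\to\cQ^\vee$, so it has class $2g$. Hence $c_1(\cP^\vee)=3g$.

The pull-back of the divisor $Y\subset\PP^5$ to $\PP(\cP)$ is $2\,\PP(\cS)+\PP(\varphi^*\cS)$. A class $\gamma\in H^4(Y,\QQ)$ has push-forward $(\gamma\cdot h^2)h^3$ in $\PP^5$. Pulling this back to $\PP(\cP)$ and pushing it forward to $U$ gives
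\[
2\alpha(\gamma)+\varphi^*\alpha(\gamma)=3(\gamma\cdot h^2)\,g.
\]
This proves the first statement. As $\varphi^*\sigma$ is extendable, we get $\varphi^*\sigma=-2\sigma$, and so $\varphi$ is \'etale. The degree is obtained by integrating $(\sigma\wedge\overline\sigma)^2$.
\end{proof}

If $W\subset F$ is an irreducible subvariety meeting $U$, we write $\varphi(W)$ for the closure of $\varphi(W\cap U)$. It has the same dimension as $W$, and $W\rat\varphi(W)$ has degree at most $16$. Since $\varphi$ is \'etale, each component of $\varphi^{-1}(\varphi(W))$ dominates $\varphi(W)$. Therefore
\begin{equation}\label{eq:total}
\deg(\varphi|_W)=16\quad\Longrightarrow\quad\varphi^{-1}(\varphi(W))=W\cap U.
\end{equation}

\begin{cor}\label{cor:divisor}
Let $D\subset F$ be a prime divisor with $\varphi^N(D)=D$ for some $N\geq1$. Then $\deg(\varphi^N|_D)<16^N$.
\end{cor}

\begin{proof}
Otherwise $\varphi$ has degree $16$ on each $\varphi^i(D)$. By \eqref{eq:total}, the non-zero class $[D]$ is fixed by $(\varphi^*)^N$, whose eigenvalues are $7^N$ and $(-2)^N$.
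\end{proof}

For surfaces we will use the following substitute.

\begin{lem}\label{lem:nine}
Let $L'\in U$ and let $H\subset\PP^5$ be a hyperplane. At most nine of the lines in $\varphi^{-1}(L')$ are contained in $H$.
\end{lem}

\begin{proof}
Choose coordinates $x_0,x_1,y_0,\dots,y_3$ with $L'=\{y=0\}$, and write the equation of $Y$ as
\[
a_{00}x_0^2+2a_{01}x_0x_1+a_{11}x_1^2+2b_0x_0+2b_1x_1+c.
\]
Here $a_{ij}$, $b_i$, and $c$ are forms in $y$ of degrees one, two, and three. The $a_{ij}$ are linearly independent, because $L'$ is of the first type. The planes containing $L'$ are parametrized by $y\in\PP^3$, and the conic residual to $L'$ has matrix
\[
\begin{pmatrix}a_{00}&a_{01}&b_0\\a_{01}&a_{11}&b_1\\b_0&b_1&c\end{pmatrix}.
\]
This matrix is nowhere zero, since $L'\in U$. Let $R\subset\PP^3$ be the locus where it has rank one, that is, where the conic is a double line. The map $L\mapsto P_L$ identifies the finite set $\varphi^{-1}(L')$ with the open subset of $R$ where this line belongs to $U$. So its image consists of isolated points of $R$. As $R$ is cut out by forms of degree at most four, a curve of degree $d$ in $\PP^3$ contains at most $4d$ isolated points of $R$.

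Assume that $L'\not\subset H$. A line $L\in\varphi^{-1}(L')$ contained in $H$ passes through the point $L'\cap H$, which we may take to be $\{x_1=0\}$. Then $P_L$ lies on the line $a_{00}=a_{01}=0$, and there are at most four possibilities.

Assume that $L'\subset H$. If $L\subset H$ and $L\neq L'$, then $P_L\subset H$. Hence $P_L$ lies on a fixed plane section of the irreducible quadric $a_{00}a_{11}=a_{01}^2$. This gives at most eight lines, besides possibly $L'$.
\end{proof}

\subsection{A covering family of abelian surfaces}

A subvariety of $F$, or a rational map to $F$, is \emph{isotropic} if the pull-back of $\sigma$ vanishes. For general $Y$ the following result is due to Voisin (see \cite{V1,AV}). We recall the argument and then specialize.

\begin{prop}\label{prop:cover}
There exist a smooth connected variety $B$, an abelian scheme $\cA\to B$ of relative dimension two, and a dominant rational map $f\colon\cA\rat F$ with the following property. For each $b\in B$, the map $f$ restricts to a dominant rational map from $\cA_b$ to an isotropic surface in $F$ whose lines all lie in one hyperplane.
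\end{prop}

\begin{proof}
The first two steps take place over $\CC$.

\smallskip
\noindent{\it Step 1: a general line on a general cubic.}
Let $\{q=r=0\}\subset\PP^3$ be an irreducible $(2,3)$ complete intersection with $\{q=0\}$ smooth, whose singularities are two nodes. Its normalization $C$ has genus two. The cubic threefold $X=\{x_0q+r=0\}\subset\PP^4$ has three nodes. One of them is $o=[1:0:\dots:0]$, and the other two project from $o$ to the nodes of the curve. Two general lines on $X$ through $o$ span a plane meeting $X$ in a third line. This gives a birational map from $\Sym^2C$ to the closure $\Lambda_X$ of the family of lines on $X$ not passing through $o$ (see \cite{CG}). A general secant of the curve misses the line joining its nodes. Hence a general $L\in\Lambda_X$ and the three nodes of $X$ span $\PP^4$.

Let $Y'$ be a smooth cubic fourfold having $X$ as a hyperplane section. The surface $\Lambda_X$ is isotropic in $F(Y')$. Indeed, the restriction of $\alpha$ to a resolution of $\Lambda_X$ factors, on classes of type $(3,1)$, through $H^{3,1}$ of a resolution of $X$, and this space vanishes because $X$ is rational.

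Now move the hyperplane in the three-dimensional family of hyperplanes containing $L$. To first order, the equation of $X$ changes by $\lambda q'$. Here $\lambda$ is a linear form vanishing on $L$, and $q'$ is a fixed quadric which is non-zero at the nodes, as $Y'$ is smooth. Since $L$ and the nodes span $\PP^4$, this family maps locally isomorphically to the product of the deformation spaces of the three nodes. By the implicit function theorem, every pair close to $(Y',L)$ has a hyperplane section of the same kind containing the line. So this holds on a dense Zariski open subset of the irreducible variety of pairs (cubic fourfold, line).

\smallskip
\noindent{\it Step 2: specialization.}
Let $L_0\in F(\CC)$ be a point lying on no proper subvariety defined over $\Qb$. Choose a family of pairs $(Y_t,L_t)$ over a smooth pointed curve $(\Delta,0)$, with $(Y_\CC,L_0)$ as special member and general member as in Step~1. After a finite base change and shrinking $\Delta$, we obtain hyperplanes $H_t$ and a minimal regular semistable family $\cC\to\Delta$ of curves of genus two. We also obtain an irreducible closed threefold $\cL$ in the relative Fano variety, birational to $\Sym^2_\Delta\cC$ and containing the section $L_t$.

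The fiber $\cL_0$ has pure dimension two and consists of lines in $H_0$. By continuity, the integral of $\sigma\wedge\overline\sigma$ on the cycle $\cL_0$ is zero, so all its components are isotropic. Let $\Lambda$ be a component containing $L_0$. It is not uniruled: otherwise, spreading out over $\Qb$ would show that $F$ is uniruled.

If $\cC_0$ is smooth, set $\cW:=\Sym^2_\Delta\cC$. If not, all components of $\cC_0$ have geometric genus at most one, and we let $\cW$ be the blow-up of $\cC\times_\Delta\cC$ at its ordinary double points. In both cases $\cW$ is smooth, and each component of $\cW_0$ is either ruled or birational to an abelian surface. Resolve the dominant map $\cW\rat\cL$ by blowing up smooth centers. Some component of the new special fiber dominates $\Lambda$. It is not ruled, so it is not exceptional, and thus it is birational to an abelian surface.

\smallskip
\noindent{\it Step 3: spreading out.}
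This abelian surface, its map to $F_\CC$, and $H_0$ are defined over a finitely generated extension of $\Qb$. Spreading them out gives $\cA\to B$ and $f$. The closure of the image of $f$ is defined over $\Qb$ and contains $L_0$, so it is $F$.
\end{proof}

\section{An extension class for isotropic maps}\label{sec:ext}

In this section we attach an extension of Galois representations to an isotropic map. It is a version of the $\ell$-adic Abel--Jacobi invariant used in \cite{AV}. We then use it to select a member of the family in Proposition~\ref{prop:cover}.

\subsection{Definition and general properties}

Let $T\subset H^2(F,\QQ)$ be the smallest Hodge substructure whose complexification contains $\sigma$. It is irreducible, of dimension $23-\rho(F)$. Any morphism of Hodge structures which kills $\sigma$ kills $T$. Since $T$ is the orthogonal complement of $\NS(F)$ for the form $\int\alpha\beta g^2$, the space $T_\ell:=T\otimes\QQ_\ell$ is stable under $G_K$.

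Let $B$ be smooth and geometrically connected over $K$, and let $p\colon\cV\to B$ be smooth and projective with geometrically connected fibers. Let $f\colon\cV\to F$ be a morphism which is isotropic on each fiber. As $H^1(F,\QQ_\ell)=0$, pull-back defines a morphism
\[
H^2(F,\QQ_\ell)_B[-2]\longrightarrow\tau_{[1,2]}Rp_*\QQ_\ell
\]
in the derived category of $\ell$-adic sheaves on $B$. The induced map $T_\ell\to R^2p_*\QQ_\ell$ is zero. Hence the restriction to $T_\ell[-2]$ lifts uniquely to $R^1p_*\QQ_\ell[-1]$. We get a class $e(f)$, represented by an extension of lisse sheaves
\[
0\to R^1p_*\QQ_\ell\to\cE(f)\to T_\ell\to0.
\]
The following properties are immediate from the definition.
\begin{enumerate}[(E1)]
\item The class $e(f)$ commutes with base change, and $e(f\circ k)=k^*e(f)$ for a morphism $k\colon\cV'\to\cV$ of such families over $B$.
\item The image of $e(f)$ in $\Hom(T_\ell,H^1(B_{\Qb},R^1p_*\QQ_\ell))$ is the map induced by $f^*\colon T\to H^2(\cV,\QQ)$ on the middle graded piece of the Leray filtration. In particular, $\cE(f)$ splits on $B_{\Qb}$ if and only if $f^*T\subset p^*H^2(B,\QQ)$.
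\end{enumerate}

Take $B$ to be a point. For a smooth projective variety $V$ and an isotropic rational map $f\colon V\rat F$, resolving $f$ gives a class
\[
e(f)\in\varinjlim_K\Ext^1_{G_K}\bigl(T_\ell,H^1(V,\QQ_\ell)\bigr).
\]
It does not depend on the resolution, by (E1). The group on the right depends only on $\Alb(V)$, and homomorphisms of abelian varieties act on these groups additively.

\begin{lem}\label{lem:scale}
If the image of $f$ meets $U$, then $e(\varphi\circ f)=-2\,e(f)$.
\end{lem}

\begin{proof}
Let $\tau,\wt\varphi\colon\wt F\to F$ be a smooth projective resolution of $\varphi$, with $\tau$ an isomorphism over $U$. After blowing up $V$, the map $f$ lifts to a morphism $\wt f\colon V\to\wt F$. Since $H^1(\wt F,\QQ_\ell)=0$, the construction above gives an extension of $\ker\bigl(\wt f^*\colon H^2(\wt F,\QQ_\ell)\to H^2(V,\QQ_\ell)\bigr)$ by $H^1(V,\QQ_\ell)$. Its pull-backs along $\tau^*|_{T_\ell}$ and $\wt\varphi^*|_{T_\ell}$ are $e(f)$ and $e(\varphi\circ f)$. Finally, $\wt\varphi^*+2\tau^*$ kills $\sigma$, and hence $T$.
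\end{proof}

\begin{defn}
An isotropic map $f\colon V\rat F$ is \emph{non-degenerate} if $u^*e(f)\neq0$ for every non-zero homomorphism $u$ from an abelian variety to $\Alb(V)$.
\end{defn}

By Poincar\'e reducibility, it is enough to test this on endomorphisms of $\Alb(V)$.

\subsection{The choice of an abelian surface}

\begin{prop}\label{prop:choice}
There exist an abelian surface $A$ over $\Qb$ and an isotropic rational map $f_0\colon A\rat F$ such that:
\begin{enumerate}[{\rm(a)}]
\item the closure $\Lambda_0$ of the image of $f_0$ is a surface whose lines all lie in one hyperplane;
\item $f_0$ is non-degenerate;
\item the surfaces $\Lambda_n:=\varphi^n(\Lambda_0)$ are defined and meet $U$, for all $n\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $p\colon\cA\to B$ and $f$ as in Proposition~\ref{prop:cover}. After shrinking $B$, we can resolve $f$ by a birational morphism $\cV\to\cA$, with $\cV$ smooth and projective over $B$. This does not change $R^1p_*\QQ_\ell$. Thus we have an extension $\cE=\cE(f)$ on $B$, over some number field $K$. The pull-back of $\sigma$ is an extendable form $\sigma_\cA$ on $\cA$.

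\smallskip
\noindent{\it Step 1. Let $B'\to B_\CC$ be a connected finite \'etale cover and let $\varepsilon$ be a non-zero endomorphism of $\cA_{B'}$. Then the push-out of $\cE$ along $\varepsilon^*$ does not split on $B'$.}

We may rename $B'$ as $B$. Let $z$ be the zero section. Suppose that the push-out splits. By (E2), the class of $\varepsilon^*\sigma_\cA$ comes from $B$. Restricting to $z$, we see that the extendable form $\varepsilon^*\sigma_\cA-p^*z^*\sigma_\cA$ has zero class. So it vanishes.

The form $\sigma_\cA$ is zero on the fibers of $p$. It therefore induces a pairing $T_bB\times\Lie(\cA_b)\to\CC$, which is constant along the compact fiber $\cA_b$. Evaluating the equality $\varepsilon^*\sigma_\cA=p^*z^*\sigma_\cA$ along $z$ shows that this pairing kills the non-zero subspace $d\varepsilon(\Lie(\cA_b))$. Hence the kernel of $\sigma_\cA$ contains a non-zero vertical vector at every point. But at a general point $f$ is a submersion, so this kernel is $\ker(df)$, and $f$ is an immersion on the fiber. This is a contradiction.

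\smallskip
\noindent{\it Step 2: the choice of the point.}
Let $W_1,\dots,W_r$ be the isotropic two-dimensional components of $F\setminus U$. Let $\cE_j$ be the representation of $G_K$ attached to a resolution $i_j\colon\wt W_j\to F$. Denote by $\Gamma$ the image of $\pi_1(B_K)$ in the automorphism group of a stalk of
\[
\cE\oplus\cE_1\oplus\dots\oplus\cE_r.
\]
It is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[Section~10.6]{Se}. This subgroup defines a connected finite Galois cover of $B_K$. Choose a generically finite dominant rational map from $B_K$ to an affine space. Hilbert's irreducibility theorem then gives a closed point $b\in B_K$ with a single point above it in the cover. The decomposition group at $b$ maps onto the Frattini quotient of $\Gamma$, and hence onto $\Gamma$. Choose a $\Qb$-point over $b$, and set $A:=\cA_b$ and $f_0:=f|_A$. Part (a) is clear.

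We will use the following consequence of this choice. A linear map between subquotients of the above stalk which commutes with an open subgroup of the decomposition group also commutes with an open subgroup of $\Gamma$. Hence it is invariant under the monodromy of a connected finite \'etale cover $B'\to B_\CC$.

\smallskip
\noindent{\it Step 3: proof of {\rm(b)}.}
Suppose that $\varepsilon^*e(f_0)=0$ for a non-zero endomorphism $\varepsilon$ of $A$. This means that the endomorphism $\varepsilon^*$ of $H^1(A,\QQ_\ell)$ extends to a map $\cE_b\to H^1(A,\QQ_\ell)$ which is Galois equivariant over some number field. Both maps are invariant under the monodromy of a suitable $B'$. A flat endomorphism of $R^1p_*\ZZ$ which is a morphism of Hodge structures at one point comes from an endomorphism of the abelian scheme \cite[Sections~4.1 and~4.4]{De}. So $\varepsilon$ extends to $\cA_{B'}$, and the corresponding push-out splits on $B'$. This contradicts Step~1.

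\smallskip
\noindent{\it Step 4: proof of {\rm(c)}.}
Suppose that $\Lambda_n$ is defined but does not meet $U$. It is an isotropic surface, so $\Lambda_n=W_j$ for some $j$. Then $\varphi^n\circ f_0=i_j\circ k$ for a dominant rational map $k\colon A\rat\wt W_j$. By Lemma~\ref{lem:scale}, we have $(-2)^ne(f_0)=k^*e(i_j)$. Thus, over some number field, there is a Galois equivariant map $\cE_j\to\cE_b$ whose image surjects onto $T_\ell$. The geometric monodromy acts trivially on $\cE_j$, so the monodromy of a suitable $B'$ acts trivially on this image. Hence $\cE$ splits on $B'$, which contradicts Step~1 for $\varepsilon=1$.
\end{proof}

\section{The orbit is infinite}\label{sec:infinite}

We fix $A$, $f_0$, and the isotropic surfaces $\Lambda_n$ as in Proposition~\ref{prop:choice}. In this section we show that the $\Lambda_n$ are birational to abelian surfaces and pairwise distinct. Let $j_n\colon\wt\Lambda_n\to F$ be a resolution of $\Lambda_n$.

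\begin{lem}\label{lem:abelian}
The homomorphism $a_n\colon A\to\Alb(\wt\Lambda_n)$ induced by $\varphi^n\circ f_0$ is an isogeny. The surface $\Lambda_n$ is birational to an abelian surface, and $j_n$ is non-degenerate.
\end{lem}

\begin{proof}
The homomorphism $a_n$ is surjective, and Lemma~\ref{lem:scale} gives
\[
a_n^*e(j_n)=(-2)^ne(f_0).
\]
So $e(f_0)$ vanishes on the identity component of $\ker(a_n)$. Since $f_0$ is non-degenerate, $a_n$ is an isogeny, and then $j_n$ is non-degenerate as well. The function field of $\Lambda_n$ lies between those of $\Alb(\wt\Lambda_n)$ and $A$. By Galois theory, it is the function field of the quotient of $A$ by a subgroup of $\ker(a_n)$.
\end{proof}

\begin{prop}\label{prop:distinct}
The surfaces $\Lambda_n$, $n\geq0$, are pairwise distinct.
\end{prop}

\begin{proof}
Suppose that $\Lambda_m=\Lambda_{m+N}$ with $N\geq1$, and take $m$ minimal. On an abelian surface birational to $\Lambda_m$, the map $\varphi^N$ is the composition of an isogeny $u$ and a translation. By Lemma~\ref{lem:scale},
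\[
\bigl(u-(-2)^N\bigr)^*e(j_m)=0.
\]
As $j_m$ is non-degenerate, $u$ is multiplication by $(-2)^N$, which has degree $16^N$. Therefore $\varphi$ has degree $16$ on each of $\Lambda_m,\dots,\Lambda_{m+N-1}$.

If $m>0$, then \eqref{eq:total} applied to $\Lambda_{m+N-1}$ gives $\Lambda_{m-1}=\Lambda_{m+N-1}$, against the minimality of $m$. So $m=0$, and a general line $L'\in\Lambda_1$ has $16$ preimages in $\Lambda_0$. They all lie in one hyperplane, and $L'\in U$. This contradicts Lemma~\ref{lem:nine}.
\end{proof}

\section{The orbit is not contained in a divisor}\label{sec:divisor}

This section is devoted to the proof of the following result.

\begin{thm}\label{thm:dense}
If $\rho(F)\leq14$, then $\bigcup_n\Lambda_n$ is Zariski dense in $F$.
\end{thm}

Assume that the union is not dense. By Proposition~\ref{prop:distinct}, its closure has dimension three. Each three-dimensional component contains infinitely many $\Lambda_n$, and $\varphi$ maps it onto another such component. Hence there are a prime divisor $D$ containing infinitely many $\Lambda_n$ and an integer $N\geq1$ with $\varphi^N(D)=D$. We set $\psi:=\varphi^N|_D$.

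\subsection{First integrals of the characteristic foliation}

On the smooth locus of $D$, the kernel of $\sigma|_D$ is a foliation of rank one. It is preserved by $\psi$. A Lagrangian subspace of a hyperplane in a symplectic vector space contains the kernel of the form on that hyperplane. So the foliation is tangent to every $\Lambda_n\subset D$ which is not contained in the singular locus of $D$.

We need a form of the theorem of Darboux and Jouanolou \cite{Jo}, and we recall the classical argument. A \emph{first integral} is a rational function which is constant along the leaves.

\begin{lem}\label{lem:darboux}
Consider a foliation of rank one on a smooth projective variety $X$. All but finitely many of the prime divisors to which it is tangent are poles of first integrals.
\end{lem}

\begin{proof}
Let the foliation be given by $v\in H^0(X,T_X\otimes M)$, with $M$ a line bundle. Let $E_i$ be the divisors in question, with local equations $t_i$. If a finite linear combination $\sum\lambda_ic_1(E_i)$ vanishes in $H^1(X,\Omega^1_X)$, there is a rational one-form $\eta$ which differs locally from $\sum\lambda_i\,dt_i/t_i$ by a regular form. It is closed, because $d\eta$ is holomorphic on $X$ and exact on a Zariski open subset. By tangency, $\eta(v)$ lies in the finite-dimensional space $H^0(X,M)$.

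Let $\Omega$ be the space of such forms with $\eta(v)=0$. Their residue vectors $(\lambda_i)$ form a subspace of finite codimension among all finitely supported vectors. So all but finitely many $E_i$ are poles of elements of $\Omega$. Choose a subset $\eta_1,\dots,\eta_s$ of $\Omega$ which is linearly independent over the function field and maximal with this property. Any $\eta\in\Omega$ can be written as $\sum h_k\eta_k$. By Cartan's formula, the Lie derivative along a rational vector field tangent to the foliation kills $\Omega$. Hence the $h_k$ are first integrals. A pole of $\eta$ is a pole of some $\eta_k$ or of some $h_k$.
\end{proof}

The first integrals on $D$ form a subfield of $\Qb(D)$ which is algebraically closed in $\Qb(D)$ and stable under $\psi^*$. By Lemma~\ref{lem:darboux}, its transcendence degree is one or two. Choose a smooth projective model $B$ of this field, and a resolution $j\colon\wt D\to F$ of $D$ on which the induced map
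\[
\pi\colon\wt D\to B
\]
is a morphism. Its general fiber is connected, and there is a dominant rational self-map $\chi$ of $B$ with $\pi\circ\psi=\chi\circ\pi$.

Let $B^\circ\subset B$ be a dense affine open subset over which $\pi$ is smooth. We discard finitely many of the $\Lambda_n\subset D$ and identify the others with their strict transforms in $\wt D$. By Lemma~\ref{lem:darboux}, we may assume that each of them meets $\pi^{-1}(B^\circ)$ and does not dominate $B$. Over $B^\circ$, it is then a union of fibers of $\pi$.

\subsection{The case of a fibration in curves}

\begin{prop}\label{prop:curves}
The variety $B$ is not a surface.
\end{prop}

\begin{proof}
Suppose that it is. The fibers $C_b$, $b\in B^\circ$, are then tangent to the kernel of the closed form $j^*\sigma$. Hence $j^*\sigma=\pi^*\sigma_B$ for a non-zero two-form $\sigma_B$. Taking the trace from a smooth multisection of $\pi$ shows that $\sigma_B$ is holomorphic on $B$. We have $\chi^*\sigma_B=(-2)^N\sigma_B$, and integrating $\sigma_B\wedge\overline\sigma_B$ gives
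\begin{equation}\label{eq:base}
\deg\chi=4^N.
\end{equation}
We claim that $\psi$ has degree $4^N$ on a general fiber as well.

Let $I$ be the space of global sections of $R^1\pi_*\QQ$ on $B^\circ$, and let $\iota_b\colon I\to H^1(C_b,\QQ)$ be the inclusion. The restriction $H^1(\wt D,\QQ)\to I$ is surjective \cite[Section~4.1]{De}. By Poincar\'e reducibility, $\iota_b\otimes\QQ_\ell$ is a split injection of Galois representations over some number field, for each $b\in B^\circ(\Qb)$.

Consider the extension $\cE(j)$ attached to the family of curves over $B^\circ$. From $j^*\sigma=\pi^*\sigma_B$ we get $j^*T\subset\pi^*H^2(B,\QQ)$. So $\cE(j)$ splits on $B^\circ_{\Qb}$, by (E2). Its global sections over $\Qb$ therefore form an extension $e_0$ of $T_\ell$ by $I\otimes\QQ_\ell$, as representations of $G_K$. Restricting sections to a stalk gives
\begin{equation}\label{eq:constant}
e(j|_{C_b})=\iota_b(e_0)\qquad\text{for all }b\in B^\circ(\Qb).
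\end{equation}

The class $e_0$ is non-zero over every number field. Indeed, take for $C_b$ a general fiber among those contained in one of the $\Lambda_n$. By Lemma~\ref{lem:abelian}, the Albanese map of $\wt\Lambda_n$ is birational, so it does not contract $C_b$. Since $j_n$ is non-degenerate, $e(j|_{C_b})\neq0$.

Now let $b\in B^\circ(\Qb)$ be general, and let $\psi_b\colon C_b\to C_{\chi(b)}$ be the map induced by $\psi$. The endomorphism $\psi^*$ of $H^1(\wt D,\QQ)$ descends to an endomorphism $u$ of the Hodge structure $I$, with $\psi_b^*\circ\iota_{\chi(b)}=\iota_b\circ u$. By Lemma~\ref{lem:scale} and \eqref{eq:constant},
\[
(-2)^N\iota_b(e_0)=e(\varphi^N\circ j|_{C_b})=\psi_b^*\,\iota_{\chi(b)}(e_0)=\iota_b(u(e_0)).
\]
Thus $u-(-2)^N$ kills $e_0$ and is not invertible. Its kernel is a non-zero Hodge substructure of $I$. So there is a holomorphic one-form $\omega$ on $\wt D$, non-zero on the fibers, such that
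\[
\psi_b^*(\omega|_{C_{\chi(b)}})=(-2)^N\omega|_{C_b}.
\]
The non-zero number $\int_{C_b}\omega\wedge\overline\omega$ does not depend on $b$. Hence $\deg\psi_b=4^N$, as claimed.

Together with \eqref{eq:base}, this gives $\deg\psi=16^N$, which contradicts Corollary~\ref{cor:divisor}.
\end{proof}

\subsection{The case of a fibration in surfaces}

\begin{prop}\label{prop:surfaces}
If $B$ is a curve, then $\dim T\leq8$.
\end{prop}

\begin{proof}
Infinitely many $\Lambda_n$ are smooth fibers of $\pi$. By Lemma~\ref{lem:abelian}, the local system $\mathbb V:=R^1\pi_*\QQ$ on $B^\circ$ has rank four. The map $\chi$ has infinite order, since otherwise some $\Lambda_n$ would be periodic.

Let $K$ be a field of definition of $Y$, $A$, and $f_0$. All the surfaces $\Lambda_n$ are defined over $K$, and their Albanese varieties are $K$-isogenous to $A$. By Faltings' finiteness theorem for isogeny classes \cite{Fa}, these fall into finitely many isomorphism classes. An abelian variety has finitely many polarizations of given degree, up to automorphism \cite{NN}. Choose a polarization of the relative Albanese variety of $\pi$ over $B^\circ$. Its moduli map takes some value infinitely often, so it is constant. Hence $\mathbb V$ has finite monodromy.

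Let $B'\to B$ be the Galois cover of smooth projective curves defined by the kernel of the monodromy. Since $\psi$ maps general fibers dominantly to fibers, $\chi^*\mathbb V\cong\mathbb V$ on a dense open subset. So the composition of $B'\to B$ with $\chi$ also trivializes $\mathbb V$, and $\chi$ lifts to a non-constant self-map of $B'$. This lift has infinite order. Therefore $B'$ has genus at most one.

Let $B'^\circ$ be the preimage of $B^\circ$, and set $D':=\wt D\times_BB'^\circ$. The pull-back of $\sigma$ to $D'$ is non-zero and extendable. As $T$ is irreducible, the map $T\to H^2(D',\QQ)$ is injective. The fibers of $\pi$ are surfaces tangent to the kernel of $j^*\sigma$, so they are isotropic, and $T$ restricts to zero on them. Since $B'^\circ$ is affine, the Leray spectral sequence gives an injection of mixed Hodge structures
\[
T\hookrightarrow H^1(B'^\circ,\QQ)\otimes\mathbb V_b.
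\]
Its image lies in the weight two part $H^1(B',\QQ)\otimes\mathbb V_b$, which has dimension at most eight.
\end{proof}

If $\rho(F)\leq14$, then $\dim T\geq9$. So Propositions~\ref{prop:curves} and~\ref{prop:surfaces} exclude both possibilities for $B$, and Theorem~\ref{thm:dense} is proved.

\section{Potential density}\label{sec:proof}

We now deduce the Main Theorem and its application to K3 surfaces.

\subsection{Proof of Part~\eqref{m1} of the Main Theorem}

\noindent{\it Case $\rho(F)\leq14$.}
Rational points on an abelian variety are potentially dense (see \cite[Section~3]{HT}). Choose $K$ such that $Y$, $A$, and $f_0$ are defined over $K$ and $A(K)$ is dense in $A$. The maps $\varphi^n\circ f_0$ are all defined over $K$, so $\Lambda_n(K)$ is dense in $\Lambda_n$ for every $n$. By Theorem~\ref{thm:dense}, $F(K)$ is dense in $F$.

\smallskip
\noindent{\it Case $\rho(F)\geq15$.}
Let $q$ be the Beauville--Bogomolov form. The lattice $H^2(F,\ZZ)$ embeds primitively in an even unimodular lattice of rank $24$. Hence the discriminant group of $\NS(F)$ is generated by at most $24-\rho(F)\leq9$ elements. An even indefinite lattice splits off a hyperbolic plane as soon as its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary~1.13.5]{Ni}. So
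\[
\NS(F)=\langle v_1,v_2\rangle\oplus N',\qquad q(v_1)=q(v_2)=0,\quad(v_1,v_2)=1.
\]

The class $g$ has square $6$ and pairs evenly with all of $H^2(F,\ZZ)$ \cite{BD}. Its component in $\langle v_1,v_2\rangle$ is therefore divisible by two. So its component $g'\in N'$ also pairs evenly with $H^2(F,\ZZ)$, and $q(g')\equiv6\pmod 8$. For a suitable integer $k$, the class $\delta:=g'+2(v_1+kv_2)$ has square $-2$. Then $H^2(F,\ZZ)=\delta^\perp\oplus\ZZ\delta$, with $\delta^\perp$ even and unimodular of signature $(3,19)$.

By the surjectivity of the period map, $\delta^\perp$ is Hodge isometric to $H^2(S,\ZZ)$ for a complex projective K3 surface $S$ with $\rho(S)\geq14$. Two varieties of $K3^{[2]}$-type with Hodge isometric second cohomology are birational, by the Torelli theorem of Verbitsky and Markman \cite[Section~9]{Ma}. Thus $F_\CC$ is birational to $S^{[2]}$. After spreading out and specializing, we may assume that $S$ and the birational map are defined over $\Qb$, still with $\rho(S)\geq14$. A K3 surface of Picard number at least five is elliptic, and rational points on elliptic K3 surfaces are potentially dense \cite{BT}. As $S\times S$ dominates $F$, we are done.\qed

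\subsection{Proof of Parts~\eqref{m2} and~\eqref{m3} of the Main Theorem}

Assume that $Y$ contains no plane. We use a construction of Voisin \cite[Proposition~4.8]{V2}. Two general lines $L,L'\subset Y$ span a $\PP^3$ which cuts $Y$ in a smooth cubic surface. On this surface, $|h+L-L'|$ is a net of twisted cubics. Every twisted cubic on a smooth cubic surface belongs to such a net. These nets form the projectivization of a vector bundle over an open subset of $F\times F$, which dominates $M_3(Y)$ and hence $Z(Y)$. So Part~\eqref{m2} follows from Part~\eqref{m1}.

For Part~\eqref{m3}, we identify $J(Y)$ with the relative Albanese variety of the Fano surfaces $F(Y\cap H)$, where $Y\cap H$ is smooth \cite{CG}. The variety $\mathcal I$ of pairs $(L,H)$ with $L\subset Y\cap H$ is open in a Zariski locally trivial $\PP^3$-bundle over $F$. So $\mathcal I(K)$ is dense for a suitable $K$. The Fano surfaces have degree $45$, and we define
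\[
s\colon\mathcal I\to J(Y),\qquad s(L,H):=\mathrm{alb}\bigl(45[L]-g^2|_{F(Y\cap H)}\bigr).
\]
For fixed $H$, the image of $s$ lies in no translate of a proper abelian subvariety. Hence a very general complex point of it generates a dense subgroup of the fiber. So the images of the maps $m\cdot s$, $m\in\ZZ$, have dense union in $J(Y)$. These maps are all defined over one number field, which proves Part~\eqref{m3}.\qed

\subsection{Hilbert squares of K3 surfaces}

Hassett and Tschinkel \cite{HT} showed that every K3 surface over a number field has some Hilbert scheme of points on which rational points are potentially dense. In the following degrees, two points are enough.

\begin{cor}\label{cor:K3}
Let $S$ be a K3 surface over a number field, of geometric Picard number one and degree $d=2(n^2+n+1)$, with $n\geq2$. Then rational points are potentially dense on $S^{[2]}$.
\end{cor}

\begin{proof}
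Let $H_S$ be the polarization and let $2\delta$ be the class of the exceptional divisor of $S^{[2]}$. As in \cite[Section~6.1]{Ha}, the class $2H_S-(2n+1)\delta$ has square $6$ and divisibility two. Its orthogonal complement thus defines a point of the period space of cubic fourfolds. The corresponding lattice of Hodge classes has rank two and discriminant $d>6$. The image of the period map is the complement of the divisors of discriminants $2$ and $6$ \cite{La,Lo}, so this point is the period of a smooth complex cubic fourfold $Y$. By the Torelli theorem, $S^{[2]}_\CC$ is birational to $F(Y)$. After specializing, we may assume that $Y$ and the birational map are defined over $\Qb$, and Part~\eqref{m1} applies.
\end{proof}

\end{document}
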